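\documentclass{amsart}
\usepackage{amssymb,tikz-cd,enumitem}
\setenumerate{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Fuk}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\QH}{\operatorname{QH}}
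\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[The Fukaya category of the odd character variety]{Generating the Fukaya Category\\ of the Odd Character Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_g$ be the odd $\SU(2)$ character variety of a surface of genus $g$, or equivalently the moduli space of stable rank $2$ bundles with fixed determinant of odd degree. We prove, in every genus and over every algebraically closed field $\kk$, that the closed-open string map identifies the quantum cohomology of $N_g$ with the Hochschild cohomology of its monotone Fukaya category, and we give explicit split-generators. In characteristic $0$ we further show that the mapping class group orbit of any non-zero object split-generates its summand. Consequently the orbit of a Lagrangian $L$ split-generates the whole category exactly when the length-zero closed-open map with $\kk[\rH_1(L;\ZZ)]$ coefficients has nilpotent kernel. The graph potential torus of Belmans--Galkin--Mukhopadhyay passes this test. In characteristic $2$ the category is split-generated by the orbit of a product of $3$-spheres.
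\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Fukaya category of the odd character variety}

Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary circle, and let $\Gamma_g$ be its mapping class group. The \emph{odd character variety}
\[
N_g=\Bigl\{(A_1,B_1,\dots,A_g,B_g)\in\SU(2)^{2g} \Bigm| \prod_j[A_j,B_j]=-1\Bigr\}\Big/\text{conjugation}
\]
is a closed monotone symplectic manifold of dimension $6g-6$, on which $\Gamma_g$ acts by symplectomorphisms. Its monotone Fukaya category \cite{Sheridan} has a piece $\Fuk(N_g)_\lambda$ for each $\lambda$ in the coefficient field $\kk$, containing the Lagrangian branes whose count of Maslov index $2$ discs is $\lambda$. This is one of the oldest examples in the subject. In the programme of Donaldson and Fukaya \cite{Fukaya} for extending instanton Floer theory to $3$-manifolds with boundary, it is the category assigned to a surface.

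There are two basic problems about it. The first is to find objects that split-generate. The second is to prove Kontsevich's prediction \cite{Kontsevich} that the closed-open string map
\begin{equation}\label{eqCO}
\CO\colon\ \QH^*(N_g)\to\bigoplus_\lambda\HH^*(\Fuk(N_g)_\lambda)
\end{equation}
is an isomorphism. The left-hand side is the instanton Floer cohomology of the product of a circle with the closed surface \cite{DS,MunozQH}, so the second problem asks whether the proposed field theory gives the right answer on that product.

In genus $2$ the category is understood through work of I.~Smith \cite{ISmith}. In higher genus, Mu\~noz computed the quantum cohomology \cite{MunozQH,MunozFloer}, and Wehrheim--Woodward established an exact triangle for Dehn twists \cite{WW}. Belmans--Galkin--Mukhopadhyay constructed monotone tori and proposed their disc potentials as mirrors \cite{BGM,BGM2}. General generation criteria are available \cite{Abouzaid,Sheridan,GanatraAuto,AFOOO}, but to our knowledge their hypotheses have not been verified for the whole category when $g\geq3$, and both problems have remained open there. The goal of this paper is to solve them for all $g$.

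\subsection{Floer cohomology with coefficients}

A related idea is due to J.~Smith \cite{JSmith}: a Hochschild class can be detected at length zero if it is allowed to act on a family of objects.His family is the brane $\bL$ obtained by giving a Lagrangian $L$ the tautological local system over $S=\kk[\rH_1(L;\ZZ)]$. This brane represents a module over the Fukaya category. A commuting square compares the action of $\CO$ on that module with the map
\[
\CO^0_\bL\colon\ \QH^*(X)\to\HF^*_S(\bL,\bL).
\]
A Yoneda argument then shows that, after completion, the comparison loses no information.

A similar square and Yoneda argument appear in our use of the method of resolving the diagonal \cite{AS}. There the coefficients are a second Fukaya category, so that the family is a Lagrangian correspondence. We also use $\CO^0_\bL$ itself, for a torus over a ring of mixed characteristic, to handle the summands that the correspondences miss.

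\subsection{The motivating example}

The manifold $N_2$ is an intersection of two quadrics in $\mathbb{CP}^5$. Over $\mathbb{C}$, quantum multiplication by $c_1$ has eigenvalues $0$, $8$ and $-8$, with multiplicities $6$, $1$ and $1$. The summand $\Fuk(N_2)_0$ is split-generated by Lagrangian spheres \cite{ISmith}. The mechanism goes back to Seidel \cite[Section~5]{Seidel}: a relation among positive Dehn twists produces an endomorphism of the identity functor, and the spheres generate wherever this endomorphism is nilpotent. The other two summands are generated by a torus.

In higher genus the spheres become coisotropic submanifolds fibred over $N_{g-1}$, and nilpotency is needed on $2g-3$ non-semisimple factors of quantum cohomology. We obtain it without calculating the endomorphism. If the endomorphism is invertible on a local factor, then that factor annihilates the homology class of the coisotropic. By Mu\~noz's results this leaves at most two factors, and a torus takes care of these. For all the others we can use induction on $g$.

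\subsection{Ingredients}

For $g\geq2$ let $V\subset N_g$ be the locus $A_g=-1$. It is coisotropic, and forgetting $B_g$ defines a fibration
\[
\pi\colon\ V\to N_{g-1}
\]
whose fibres are the isotropic leaves, copies of $\SU(2)=S^3$.

Let $T_g\subset N_g$ be the monotone Lagrangian torus of Belmans--Galkin--Mukhopadhyay, recalled in Section~\ref{sscTorus}, and let $T_1$ be the point $N_1$. For $1\leq h\leq g$ define Lagrangians $L_{g,h}\subset N_g$ by
\[
L_{g,g}=T_g\qquad\text{and}\qquad L_{g,h}=\pi^{-1}(L_{g-1,h})\quad\text{for }h<g.
\]
In particular $L_{g,1}=\{A_2=\dots=A_g=-1\}$ is diffeomorphic to $(S^3)^{g-1}$. By a \emph{translate} of a Lagrangian or an object we mean its image under an element of $\Gamma_g$.

\subsection{Main results}

Fix $g\geq2$ and an algebraically closed field $\kk$.

\begin{mainthm}[Propositions~\ref{propResolved} and~\ref{propInduction}]\label{TheoremA}
The map \eqref{eqCO} is an isomorphism. Each $\Fuk(N_g)_\lambda$ is homologically smooth, and is split-generated by finitely many branes supported on translates of $L_{g,1},\dots,L_{g,g}$. If $\Char\kk=2$, then translates of $L_{g,1}$ suffice.
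\end{mainthm}

The proof also identifies the categorical trace of every symplectomorphism. Write $\calM_{\Gr(\phi)}$ for the bimodule defined by the graph of $\phi$.

\begin{maincor}[Proposition~\ref{propResolved}\,\ref{resTrace}]\label{CorollaryB}
For any symplectomorphism $\phi$ of $N_g$, fixed point Floer cohomology satisfies
\[
\HF^*(\phi)\cong\bigoplus_\lambda\HH^*\bigl(\Fuk(N_g)_\lambda,\calM_{\Gr(\phi)}\bigr).
\]
\end{maincor}

When $\phi$ is a mapping class, Dostoglou--Salamon \cite{DS} identify the left-hand side with the instanton Floer cohomology of its mapping torus.

In characteristic $0$ the particular choice of generators turns out not to matter, because the action of $\Gamma_g$ on each summand is irreducible in the following sense.

\begin{mainthm}[Proposition~\ref{propIrreducible}]\label{TheoremC}
If $\Char\kk=0$, then the translates of any non-zero object in the split-closed derived category of $\Fuk(N_g)_\lambda$ split-generate that category.
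\end{mainthm}

In particular, for any two non-zero objects $K$ and $L$ of $\Fuk(N_g)_\lambda$ there is a mapping class $\phi$ with $\HF^*(K,\phi(L))\neq0$.

The generation criterion of \cite{JSmith} asks for a completion of $\CO^0_\bL$ to be injective. On $N_g$, if translates are allowed, injectivity modulo nilpotents is both necessary and sufficient.

\begin{maincor}\label{CorollaryD}
Let $\Char\kk=0$, and let $L\subset N_g$ be a closed, connected, oriented, spin, monotone Lagrangian. Its translates, with rank-$1$ local systems, split-generate every $\Fuk(N_g)_\lambda$ if and only if the kernel of $\CO^0_\bL$ is nilpotent.
\end{maincor}

For the torus $T_g$, with disc potential $W$, this has an interpretation in mirror symmetry: finitely many copies of the chart $(\operatorname{Spec}S,W)$ see the whole category.

\begin{maincor}\label{CorollaryE}
If $\Char\kk=0$, then finitely many translates of $T_g$, with local systems of order dividing $4$, split-generate every $\Fuk(N_g)_\lambda$. An object is zero if and only if the localised mirror functors \cite{CHL} of these translates all send it to contractible matrix factorisations of $W-\lambda$.
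\end{maincor}

\begin{Example}
The Lagrangian $L_{g,1}$ is simply connected, so has minimal Maslov number $4$ and lies in $\Fuk(N_g)_0$. It is a non-zero object, since it meets $\{B_2=\dots=B_g=-1\}$ transversely in one point. In characteristic $0$ its translates therefore split-generate $\Fuk(N_g)_0$.
\end{Example}

\begin{Remark}
The summands are expected to be related to Fukaya categories of symmetric products of the surface \cite{ISmith,BGM2}. We do not prove such an identification, and we do not treat bundles of higher rank.
\end{Remark}

\subsection{Structure of the paper}

Section~\ref{secSetup} states the results we take from the literature. Apart from general Floer theory, these are Mu\~noz's calculation, the Wehrheim--Woodward triangle, and the formula for the disc potential of $T_g$. Section~\ref{secCoefficients} treats correspondences as coefficients, and Section~\ref{secTorus} studies the torus. Section~\ref{secThmA} combines them to prove Theorem~\ref{TheoremA} and Corollary~\ref{CorollaryB}. Section~\ref{secThmC} proves the remaining results.

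\section{Setup}\label{secSetup}

\subsection{Conventions}

All symplectic manifolds are closed, simply connected and spin, with $[\omega]=c_1$. Each carries a background class $b\in\rH^2(X;\ZZ/2)$, which twists both its quantum product $\star$ and its Fukaya category, and which we suppress from the notation. The main results concern $b=0$, but our inductions require us to prove them for all $b$.

A \emph{brane} is a closed, connected, oriented, monotone Lagrangian with a relative spin structure and a rank-$1$ local system. A simply connected Lagrangian has at most one brane structure up to shift. Categories are $\ZZ/2$-graded, and we ignore shifts when writing exact triangles and isomorphisms.

We write $\calD(X)_\lambda$ for the split-closed derived category of $\Fuk(X)_\lambda$, and $\langle\cdots\rangle$ for the thick subcategory split-generated by a list of objects. Let $e_\lambda\in\QH^*(X)$ be the unit of the generalised $\lambda$-eigenspace of $c_1\star$.

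We use the following standard facts. For \ref{fSplit}--\ref{fField} see \cite[Appendix~A]{JSmith}, and for the rest see \cite{Sheridan,BC}.

\begin{Proposition}\label{propFacts}\
\begin{enumerate}
\item\label{fSplit} For each $E\in\calD(X)_\lambda$ the map $\CO^0_E\colon\QH^*(X)\to\End^*(E)$ is a unital homomorphism into the graded centre. An even idempotent $e$ splits the category orthogonally, with $E=E_e\oplus E_{1-e}$, and $E_e=0$ if and only if $\CO^0_E(e)=0$.
\item\label{fAKS} Every $E\in\calD(X)_\lambda$ satisfies $E=E_{e_\lambda}$.
\item\label{fField} If $e\star\QH^*(X)$ is one-dimensional, then any non-zero object of the $e$-summand split-generates it.
\item\label{fOC} For a brane $L$, the open-closed map $\OC^0\colon\HF^*(L,L)\to\QH^*(X)$ is $\QH^*(X)$-linear. The class $\OC^0(1_L)$ is $\pm\PD[L]$ modulo classes whose degree is lower by at least the minimal Maslov number.
\item\label{fDiag} The maps $\CO^0$ are compatible with the K\"unneth isomorphisms for product branes. For the diagonal $\Delta\subset X^-\times X$, the map $\CO^0_\Delta$ sends each of $\QH^*(X^-)\otimes1$ and $1\otimes\QH^*(X)$ isomorphically to $\HF^*(\Delta,\Delta)$.
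\end{enumerate}
\end{Proposition}

Quantum cohomology, Floer cohomology, $\CO^0$ and $\OC^0$ are also defined over any commutative ring, compatibly with change of coefficients.

\subsection{Correspondences}

A brane $K\in\Fuk(Y)_\mu$ has a dual brane in $Y^-$, with disc count $-\mu$. For $L\in\Fuk(X)_\mu$ we write $K\times L$ for the resulting object of $\Fuk(Y^-\times X)_0$, and call it a \emph{product of type $\mu$}. For $P\in\calD(Y^-\times X)_0$ and an idempotent $e\in\QH^*(X)$, we abbreviate $P_{1\otimes e}$ to $P_e$.

The extended Fukaya category has as objects sequences of correspondences from a point to $X$. Let $\calD^\#(X)_\lambda\supset\calD(X)_\lambda$ be the split-closed derived category of those sequences whose disc counts sum to $\lambda$. The next theorem collects what we need from quilt theory. See \cite{EL} for its use with tori and local systems over an arbitrary field.

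\begin{Theorem}[{\cite{MWW,LL}, \cite[Section~7]{AS}, \cite[Section~3]{ISmith}}]\label{thmQuilts}
Each $P\in\calD(Y^-\times X)_0$ defines exact functors $\Phi_P\colon\calD^\#(Y)_\lambda\to\calD^\#(X)_\lambda$, with the following properties.
\begin{enumerate}
\item For fixed $E$ the assignment $P\mapsto\Phi_P(E)$ is exact, and $\Phi_\Delta\cong\id$.
\item\label{qCompose} If a geometric composition of branes $P'\circ P$ is transverse, embedded and monotone, then $\Phi_{P'}\Phi_P\cong\Phi_{P'\circ P}$. Likewise $\Phi_P(K)\cong P\circ K$ for a brane $K$, under the same hypotheses.
\item\label{qProduct} If $K\times L$ has type $\mu$, then $\Phi_{K\times L}(E)$ is $\Hom^*(K,E)\otimes L$ when $\mu=\lambda$, and is zero otherwise.
\end{enumerate}
\end{Theorem}

There is a parallel statement for bimodules, for which see also \cite{GanatraThesis}.

\begin{Theorem}\label{thmBimodules}
Counting quilted strips defines an exact functor $P\mapsto\calM_P$ from $\calD(Y^-\times X)_0$ to the derived category of bimodules over $\Fuk(Y)_\lambda$ and $\Fuk(X)_\lambda$. It sends $\Delta$ to the diagonal bimodule. It sends products of type $\lambda$ to tensor products of Yoneda modules, and is full and faithful on them. It sends products of other types to zero.
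\end{Theorem}

In both theorems the vanishing for $\mu\neq\lambda$ holds because the quilted Floer complex has a tensor factor which is a matrix factorisation of the non-zero scalar $\lambda-\mu$.

\subsection{Quantum cohomology}

For $g\geq2$ the manifold $N_g$ is simply connected and has torsion-free cohomology, with $\rH^2(N_g;\ZZ)=\ZZ\alpha$ and $c_1=2\alpha$ \cite{AB}. The background class is therefore $0$ or $\alpha$. An orientation-reversing diffeomorphism of $\Sigma$ induces a symplectomorphism $N_g^-\cong N_g$.

\begin{Theorem}[Mu\~noz \cite{MunozQH,MunozFloer}]\label{thmMunoz}
Work over an algebraically closed field of characteristic $0$, with $g\geq2$ and $b=0$.
\begin{enumerate}
\item The eigenvalues of $c_1\star$ are indexed by the integers $m$ with $|m|\leq g-1$. They are $8m$ if $m\equiv g-1\bmod2$, and $8m\ii$ otherwise. Each generalised eigenspace is a local algebra.
\item\label{mTop} The two \emph{extremal} eigenvalues, with $|m|=g-1$, have one-dimensional generalised eigenspaces.
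\item\label{mOdd} If $\lambda$ is a non-extremal eigenvalue, then $e_\lambda\star\psi\neq0$ for every non-zero $\psi\in\rH^3(N_g)$.
\end{enumerate}
\end{Theorem}

To extract this from the references, recall that Mu\~noz writes $\QH^*(N_g)$ as $\bigoplus_{j<g}\Lambda^j_0\rH^3\otimes R_{g-j}$. Here $\Lambda^j_0$ is the primitive part of the exterior power, $R_g$ is the $\operatorname{Sp}(2g,\ZZ)$-invariant subring, and each $R_r$ is a quotient of $R_{r+1}$. The ring $R_r$ has one local factor for each $m$ with $|m|<r$, and those with $|m|=r-1$ are one-dimensional. Part~\ref{mOdd} comes from the summand $j=1$.

Taking $b=\alpha$ changes the sign of the quantum parameter, which has degree $4$. After rescaling $\rH^j$ by the $j$th power of a primitive eighth root of unity, we see that the theorem still holds, with the eigenvalues multiplied by $\ii$.

\subsection{Dehn twists}\label{sscTwists}

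The coisotropic $V$ determines Lagrangians
\[
C=\{(\pi(x),x)\mid x\in V\}\subset N_{g-1}^-\times N_g
\qquad\text{and}\qquad
Z=V\times_{N_{g-1}}V\subset N_g^-\times N_g.
\]
They are simply connected, so are monotone with minimal Maslov number $4$ and disc count zero. The same holds for the graph $\Gr(\phi)=\{(x,\phi(x))\}$ of any symplectomorphism.

By the Gysin sequence, $\pi^*$ is an isomorphism on $\rH^2(-;\ZZ/2)$. Given a background class on $N_g$, there is thus a unique background class on $N_{g-1}$ for which $C$ is relatively spin. We always use this one. Then $Z$ is the embedded composition of the branes $C$ and $C^t$.

If $L\subset N_{g-1}$ is a brane, then the composition $C\circ L=\pi^{-1}(L)$ is transverse and embedded. It is also monotone. Indeed, a disc in $V$ with boundary on $\pi^{-1}(L)$ has the same area and Maslov index as its projection. Since $V$ is simply connected, any other disc class differs from one of these by a sphere.

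\begin{Theorem}[{Wehrheim--Woodward \cite[Sections~3 and~7]{WW}}]\label{thmTriangle}
Let $t\in\Gamma_g$ be the Dehn twist, of the appropriate handedness, about the curve with holonomy $A_g$. Its action on $N_g$ is Hamiltonian isotopic to a fibred Dehn twist in $V$, and there is an exact triangle
\begin{equation}\label{eqTriangle}
Z\to\Delta\to\Gr(t)\to
\end{equation}
in $\calD(N_g^-\times N_g)_0$.
\end{Theorem}

The description of the action goes back to Callahan and Seidel. The triangle is stated in \cite{WW} with the formal composition of $C$ and $C^t$, which is isomorphic to $Z$ by geometric composition. Mak--Wu \cite{MakWu} give another proof in characteristic $2$.

\subsection{The torus}\label{sscTorus}

Consider a connected trivalent graph of genus $g$, with edge set $\mathsf{E}$. It has $2g-2$ vertices and $3g-3$ edges. Choose a sign $s(v)$ at each vertex so that $\prod_vs(v)=-1$, and take a variable for each edge. Writing $x_{v,1}$, $x_{v,2}$, $x_{v,3}$ for the variables of the edges at $v$, the \emph{graph potential} is
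\begin{equation}\label{eqW}
W=\sum_vW_v,\qquad\text{where}\quad
W_v=\sum_{\substack{\varepsilon\in\{\pm1\}^3\\ \varepsilon_1\varepsilon_2\varepsilon_3=s(v)}}
x_{v,1}^{\varepsilon_1}\,x_{v,2}^{\varepsilon_2}\,x_{v,3}^{\varepsilon_3}.
\end{equation}

\begin{Theorem}[Belmans--Galkin--Mukhopadhyay \cite{BGM}]\label{thmBGM}
For each $g\geq2$ there is such a graph, and a monotone Lagrangian torus $T_g\subset N_g$, whose disc potential for $b=0$ is $W$. Here $\rH_1(T_g;\ZZ)$ is identified with a lattice between $2\ZZ^{\mathsf{E}}$ and $\ZZ^{\mathsf{E}}$.
\end{Theorem}

They construct many such tori. We fix one in each genus, and the choice will not matter.

\section{Correspondences as coefficients}\label{secCoefficients}

Let $P$ be a brane in $\Fuk(Y^-\times X)_0$. The functor of Theorem~\ref{thmBimodules} gives a map $\Theta\colon\HF^*(P,P)\to\End^*(\calM_P)$. Hochschild cochains of $\Fuk(X)_\lambda$ also act on $\calM_P$, by insertion into its structure maps. The next result is the analogue of \cite[Theorem~B]{JSmith}, with $P$ in the role of $\bL$. For $P=\Delta$ it is Ganatra's comparison of the ordinary and two-pointed closed-open maps \cite[Proposition~5.6]{GanatraThesis}.

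\begin{Lemma}\label{lemSquare}
The following diagram commutes, up to a sign depending only on degree:
\[
\begin{tikzcd}[column sep=4em]
\QH^*(X)\arrow{r}{\CO}\arrow{d}[swap]{\CO^0_P(1\otimes-)}&\HH^*(\Fuk(X)_\lambda)\arrow{d}{\mathrm{insert}}\\
\HF^*(P,P)\arrow{r}{\Theta}&\End^*(\calM_P).
\end{tikzcd}
\]
\end{Lemma}

\begin{proof}
The structure maps of $\calM_P$ count quilted strips $\RR\times[0,2]$ modulo translation. The lower half maps to $Y$, the upper half maps to $X$, the seam $\RR\times\{1\}$ maps to $P$, and there are inputs along both outer boundaries. The map $\Theta$ counts the same strips with one more input on the seam.

Fix a pseudocycle Poincar\'e dual to $a\in\QH^*(X)$. Define a pre-endomorphism $\tau$ of $\calM_P$ by counting rigid strips which have no input on the seam, but have a marked point moving freely in $\RR\times(1,2)$ and mapping to the pseudocycle. Choose regular perturbation data by induction on the number of inputs, compatibly with those already chosen on degenerate domains. Orient the moduli spaces as for the structure maps, giving the position of the new point its complex orientation.

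The ends of the one-dimensional moduli spaces are of three kinds.
\begin{enumerate}[label=(\alph*)]
\item The strip breaks, or a disc carrying boundary inputs but not the marked point splits off. These ends contribute the differential of $\tau$.
\item The marked point approaches the upper boundary and splits off on a disc, together with a possibly empty string of consecutive inputs. These contribute the insertion of $\CO(a)$.
\item The marked point approaches the seam and splits off on a quilted sphere. After folding along the seam, this is a disc in $Y^-\times X$ with boundary on $P$ and interior constraint $1\otimes a$. These contribute $\Theta(\CO^0_P(1\otimes a))$.
\end{enumerate}
Sphere bubbles occur in codimension at least $2$. A disc bubble carrying no inputs and no marked point would, by monotonicity, leave behind a configuration of negative virtual dimension. That configuration has stable domain because of the marked point, so it is excluded by regularity. Hence $\tau$ is a homotopy between the contributions of (b) and (c).
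\end{proof}

We now combine this with the Yoneda argument, which in this setting is the full faithfulness in Theorem~\ref{thmBimodules}. The outcome is a version of the resolution of the diagonal argument of \cite{AS,ISmith}.

\begin{Proposition}\label{propResolved}
Suppose the diagonal of $X$ lies in $\langle K_1\times L_1,\dots,K_r\times L_r\rangle$. Then the following hold.
\begin{enumerate}
\item\label{resGen} The $L_j$ with disc count $\lambda$ split-generate $\calD^\#(X)_\lambda$, so $\calD^\#(X)_\lambda=\calD(X)_\lambda$. Moreover $\Phi_{\Delta_{e_\lambda}}(E)\cong E$ for every object $E$ of this category.
\item\label{resCO} Each $\Fuk(X)_\lambda$ is homologically smooth, and $\CO\colon\QH^*(X)\to\bigoplus_\lambda\HH^*(\Fuk(X)_\lambda)$ is an isomorphism.
\item\label{resTrace} For each symplectomorphism $\phi$ preserving the background class,
\[
\HF^*(\phi)=\HF^*(\Delta,\Gr(\phi))\cong\bigoplus_\lambda\HH^*\bigl(\Fuk(X)_\lambda,\calM_{\Gr(\phi)}\bigr).
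\]
\end{enumerate}
\end{Proposition}

\begin{proof}
By Proposition~\ref{propFacts}\,\ref{fAKS} and~\ref{fDiag}, a product of type $\mu$ lies in the $(1\otimes e_\mu)$-summand. Projecting to this summand shows that $\Delta_{e_\mu}$ is split-generated by those $K_j\times L_j$ which have type $\mu$.

\ref{resGen} Apply $P\mapsto\Phi_P(E)$ to $\Delta=\bigoplus_\mu\Delta_{e_\mu}$. By Theorem~\ref{thmQuilts}\,\ref{qProduct} the summands with $\mu\neq\lambda$ go to zero, so $E\cong\Phi_{\Delta_{e_\lambda}}(E)$. This object is split-generated by the objects $\Hom^*(K_j,E)\otimes L_j$, each of which is a finite sum of shifts of $L_j$.

\ref{resCO} In the same way, the diagonal bimodule of $\Fuk(X)_\lambda$ is $\calM_{\Delta_{e_\lambda}}$. It is therefore split-generated by tensor products of Yoneda modules, which is the definition of smoothness.

Full faithfulness passes to cones and summands, so $\calM$ is full and faithful on the thick subcategory generated by products of type $\lambda$. Now take $P=\Delta$ in Lemma~\ref{lemSquare}. The left-hand arrow is an isomorphism by Proposition~\ref{propFacts}\,\ref{fDiag}. The right-hand arrow is the usual identification of Hochschild cohomology with endomorphisms of the diagonal bimodule. The bottom arrow is an isomorphism on $\End^*(\Delta_{e_\lambda})$ and vanishes on the other summands. Hence the top arrow is an isomorphism on $e_\lambda\star\QH^*(X)$ and vanishes on the other generalised eigenspaces.

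\ref{resTrace} The object $\Gr(\phi)=(\id\times\phi)(\Delta)$ is also split-generated by products. So $\calM$ identifies $\Hom^*(\Delta_{e_\lambda},\Gr(\phi)_{e_\lambda})$ with the space of bimodule morphisms from $\calM_\Delta$ to $\calM_{\Gr(\phi)}$. Summing over $\lambda$ gives the result.
\end{proof}

\section{The torus with coefficients}\label{secTorus}

In this section $g\geq2$, and we write $N$ and $T$ for $N_g$ and $T_g$.

If $\Char\kk=0$, set $\calO=\kk$. Otherwise let $\calO$ be a complete discrete valuation ring of characteristic $0$ with residue field $\kk$, containing $\ii$. Let $\KK$ be an algebraic closure of the fraction field of $\calO$. In this section `eigenvalue' means an eigenvalue of $c_1\star$ on $\QH^*(N;\KK)$.

\subsection{Critical points}

Critical values of graph potentials were matched with Mu\~noz's eigenvalues in \cite{BGM2}. We need the following integral version.

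\begin{Lemma}\label{lemCritical}
For either background class and each eigenvalue $\lambda$, there is a local system $\rho_\lambda\colon\rH_1(T;\ZZ)\to\{\pm1,\pm\ii\}$ which is a critical point of the disc potential of $T$, with critical value $\lambda$. If $\lambda$ is extremal, then the Hessian determinant at $\rho_\lambda$ is a unit in $\calO[1/2]$.
\end{Lemma}

\begin{proof}
First take $b=0$. The four vectors $\varepsilon$ appearing in $W_v$ sum to zero. So a point at which the four monomials of each $W_v$ are equal to each other is a critical point of $W$.

Choose a sign for each edge, and let $\delta(v)$ be the product of the three signs at $v$. Since the graph is connected, this realises every function $\delta$ with $\prod_v\delta(v)=1$.

Set each variable equal to the sign of its edge. Every monomial of $W_v$ then equals $\delta(v)$, so we have a critical point with value $4\sum_v\delta(v)$. An arbitrary even number $2j$ of the $2g-2$ summands can be negative, so we obtain the values
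\[
8(g-1-2j)\qquad\text{for }0\leq j\leq g-1.
\]
Next set each variable equal to $\ii$ times the sign of its edge. Every monomial of $W_v$ now equals $-\ii s(v)\delta(v)$. An arbitrary odd number $2j+1$ of the signs $s(v)\delta(v)$ can be negative, so we obtain the values
\[
-8\ii(g-2-2j)\qquad\text{for }0\leq j\leq g-2.
\]
Together these are all the eigenvalues in Theorem~\ref{thmMunoz}.

The extremal values come from the first construction with $\delta$ constant. In logarithmic coordinates $\xi$, the Hessian of $W_v$ is then
\[
\pm\sum_\varepsilon(\varepsilon_1\xi_{v,1}+\varepsilon_2\xi_{v,2}+\varepsilon_3\xi_{v,3})^2
=\pm4(\xi_{v,1}^2+\xi_{v,2}^2+\xi_{v,3}^2),
\]
with the same sign for all $v$. So the Hessian of $W$ is $\pm8$ times the standard form. This is non-degenerate over $\ZZ[1/2]$, where the lattices $\rH_1(T;\ZZ)$ and $\ZZ^{\mathsf{E}}$ agree.

Now take $b=\alpha$. The class $\alpha|_T$ vanishes, since it vanishes rationally and $\rH^2(T;\ZZ)$ is torsion-free. A lift $\hat b\in\rH^2(N,T;\ZZ/2)$ converts the spin structure on $T$ into a relative one, and multiplies the count of discs in class $\beta$ by $(-1)^{\hat b(\beta)}$ \cite[Section~8.1]{FOOO}. Writing $\mu$ for the Maslov index, the character
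\[
\beta\mapsto(-1)^{\hat b(\beta)}\,\ii^{-\mu(\beta)/2}
\]
of $\rH_2(N,T;\ZZ)$ is trivial on $\rH_2(N;\ZZ)$, because $c_1=2\alpha$. It therefore descends to a character $\kappa$ of $\rH_1(T;\ZZ)$, of order dividing $4$. The new potential is $\rho\mapsto\ii W(\kappa\rho)$, and the result follows from the case $b=0$.
\end{proof}

\subsection{The extremal factors}

Let $\psi=\PD[V]\in\rH^3(N;\ZZ)$, and let $V'\subset N$ be the locus $B_g=-1$, which also fibres over $N_{g-1}$. Each of $V$ and $V'$ meets every fibre of the other transversely in a single point. In particular $\psi\neq0$.

The even part of $\QH^*(N;\calO)$ is a finite free commutative $\calO$-algebra. By Hensel's lemma, each even idempotent $e\in\QH^*(N;\kk)$ has a unique idempotent lift $\tilde e$ to it.

\begin{Proposition}\label{propExtremal}
Let $e\in\QH^*(N;\kk)$ be a primitive even idempotent such that $\tilde e\star\psi=0$. Then $\Char\kk\neq2$, the factor $e\star\QH^*(N;\kk)$ is one-dimensional, and $T$ supports a non-zero object of the $e$-summand.
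\end{Proposition}

\begin{proof}
Over $\KK$, the idempotent $\tilde e$ is the sum of the $e_\lambda$ over a non-empty set $\Lambda$ of eigenvalues. By Theorem~\ref{thmMunoz}\,\ref{mOdd}, all elements of $\Lambda$ are extremal.

Let $\bT$ be $T$ with its tautological local system over $\calO[\rH_1(T;\ZZ)]$, and consider the class $\CO^0_\bT(\tilde e)$. At a critical point of the potential, the Floer cohomology of a monotone torus is additively isomorphic to its ordinary cohomology \cite[Proposition~3.3.1]{BC}. So the Floer cohomology of $(T,\rho_\lambda)$ over $\calO$ is free and non-zero, and embeds in the Floer cohomology over $\KK$. Proposition~\ref{propFacts}\,\ref{fAKS} over $\KK$ then gives
\begin{equation}\label{eqSpecialise}
\CO^0_\bT(\tilde e)\big|_{\rho_\lambda}=
\begin{cases}1&\text{if }\lambda\in\Lambda,\\0&\text{otherwise.}\end{cases}
\end{equation}
Fix $\lambda\in\Lambda$, and let $T^\flat$ be the brane over $\kk$ obtained by reducing $\rho_\lambda$. It is non-zero, and by \eqref{eqSpecialise} it lies in the $e$-summand.

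Suppose that $\Char\kk=2$. The eigenvalue $0$ is not extremal, so is not in $\Lambda$. But $\rho_0$ and $\rho_\lambda$ both reduce to the trivial local system. Thus \eqref{eqSpecialise} says that $\CO^0_{T^\flat}(e)$ is both $0$ and $1$, which is impossible.

If $\Char\kk=0$, then $e=e_\lambda$ and the factor is one-dimensional by Theorem~\ref{thmMunoz}\,\ref{mTop}.

Finally suppose that $\Char\kk$ is odd. By Lemma~\ref{lemCritical} the reduced critical point is non-degenerate. So $A=\HF^*(T^\flat,T^\flat)$ is the Clifford algebra of a non-degenerate form of rank $n=3g-3$ \cite[Section~4]{Sheridan}. Its graded centre is $\kk$, so $\CO^0_{T^\flat}$ is a character $\chi$ of quantum cohomology. Let $v\in A$ be the product of an orthogonal basis of generators, and let $x=\OC^0(v)$. Linearity of $\OC^0$ gives
\[
a\star x=\chi(a)x\qquad\text{for all }a\in\QH^*(N;\kk).
\]
By the Cardy relation \cite{GanatraAuto}, the Poincar\'e pairing $\langle x,x\rangle$ is, up to sign, the supertrace of $y\mapsto(-1)^{n|y|}vyv$ on $A$. This endomorphism is $y\mapsto(-1)^{|y|}v^2y$, where $v^2$ is a non-zero scalar, so its supertrace is $2^nv^2\neq0$. Therefore $x\star x=\chi(x)x$ is non-zero. It follows that $x/\chi(x)$ is an idempotent which spans a one-dimensional ideal and acts as the identity on $T^\flat$. Since $e$ is primitive, it equals this idempotent.
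\end{proof}

\section{Proof of Theorem~\ref{TheoremA}}\label{secThmA}

By Proposition~\ref{propResolved}, our task is to split-generate the diagonal by products. We do this one local factor at a time, keeping the notation of Section~\ref{secTorus}. A \emph{translate} of $Z$ means an image of $Z$ under $\Gamma_g\times\Gamma_g$.

\subsection{The factors that see the coisotropic}

\begin{Proposition}\label{propDichotomy}
Let $e\in\QH^*(N)$ be a primitive even idempotent. If $Z_e\neq0$, then $\Delta_e$ is split-generated by finitely many translates of $Z$.
\end{Proposition}

\begin{proof}
The chain relation \cite[Proposition~4.12]{FM} expresses the boundary twist of $\Sigma$ as a product of twists, all of the same handedness, about non-separating curves. The boundary twist acts on $N$ as conjugation by $-1$, so acts trivially. Hence there are conjugates $t_j=\phi_jt\phi_j^{-1}$ of $t$, for $j=1,\dots,l$, such that $t_l\cdots t_1$ acts as the identity. After conjugating the relation, we may assume that $\phi_1=\id$.

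Put $\chi_j=t_j\cdots t_1$, with $\chi_0=\id$. Applying the symplectomorphism $(\chi_{j-1}^{-1}\phi_j)\times\phi_j$ to \eqref{eqTriangle} gives a morphism $\Gr(\chi_{j-1})\to\Gr(\chi_j)$ whose cone is a translate $Z_j$ of $Z$. Here $Z_1=Z$. Projecting to the $(1\otimes e)$-summand, we obtain a sequence
\[
\Delta_e\xrightarrow{\ f_1\ }\Gr(\chi_1)_e\xrightarrow{\ f_2\ }\cdots\xrightarrow{\ f_l\ }\Gr(\chi_l)_e\cong\Delta_e,
\]
in which $f_j$ has cone $(Z_j)_e$. Let $\sigma$ be the composition. It is a homogeneous element of $\End^*(\Delta_e)\cong e\star\QH^*(N)$. The even part of this algebra is local and finite-dimensional, so $\sigma$ is either invertible or nilpotent.

Suppose it is invertible. Then $f_1$ has a left inverse $u$, and $f_1u$ is a non-zero even idempotent endomorphism of $\Gr(t)_e$. Since $\Gr(t)=(t^{-1}\times\id)(\Delta)$, this object also has endomorphism algebra $e\star\QH^*(N)$. So $f_1u$ is the identity, $f_1$ is an isomorphism, and its cone $Z_e$ is zero. This contradicts our hypothesis.

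Therefore $\sigma^r=0$ for some $r$, and $\Delta_e$ is a summand of the cone of $\sigma^r$. By the octahedral axiom this cone is an iterated extension of the $(Z_j)_e$, so $\Delta_e$ lies in $\langle Z_1,\dots,Z_l\rangle$.
\end{proof}

\subsection{The remaining factors}

\begin{Lemma}\label{lemAnnihilate}
If $e\in\QH^*(N)$ is an even idempotent with $Z_e=0$, then $\tilde e\star\psi=0$.
\end{Lemma}

\begin{proof}
Let $H=\HF^*(Z,Z;\calO)$, and consider the idempotent $\epsilon=\CO^0_Z(1\otimes\tilde e)$ in $H$. We claim that it vanishes. In characteristic $0$ this is the hypothesis. Otherwise, let $\mathfrak{m}$ be the maximal ideal of $\calO$. By universal coefficients $H/\mathfrak{m}H$ embeds in $\HF^*(Z,Z;\kk)$, so $\epsilon\in\mathfrak{m}H$. Being idempotent, $\epsilon$ then lies in $\bigcap_j\mathfrak{m}^jH$, which is zero because $H$ is finitely generated.

By Proposition~\ref{propFacts}\,\ref{fOC}, we deduce that
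\begin{equation}\label{eqKill}
(1\otimes\tilde e)\star\OC^0(1_Z)=0.
\end{equation}
Define a linear map $I\colon\rH^*(N\times N;\calO)\to\rH^*(N;\calO)$ by $I(x\otimes y)=\langle\PD[V'],x\rangle\,y$. It lowers degree by $6g-9$, and intertwines quantum multiplication by $1\otimes\tilde e$ with quantum multiplication by $\tilde e$.

Since $V'$ meets each fibre of $\pi$ transversely once, $V'\times N$ is transverse to $Z$, and the second projection maps their intersection diffeomorphically onto $V$. So $I(\PD[Z])=\pm\psi$. Any other terms of $\OC^0(1_Z)$ have degree at most $6g-10$, and are killed by $I$. Applying $I$ to \eqref{eqKill} gives the result.
\end{proof}

\begin{Lemma}\label{lemTorusDiagonal}
If $e\in\QH^*(N)$ is a primitive even idempotent with $Z_e=0$, then $\Char\kk\neq2$, and $\Delta_e$ is split-generated by a product $K\times L$ with $L$ supported on $T$.
\end{Lemma}

\begin{proof}
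By Lemma~\ref{lemAnnihilate} and Proposition~\ref{propExtremal}, the characteristic is not $2$, the factor defined by $e$ is one-dimensional, and its summand contains a non-zero brane $L$ on $T$.

By Proposition~\ref{propFacts}\,\ref{fDiag} there is an idempotent $e'\in\QH^*(N^-)$ with $\CO^0_\Delta(e'\otimes1)=\CO^0_\Delta(1\otimes e)$, and it too defines a one-dimensional factor. Its lift to $\calO$ then defines a factor of rank one, and so annihilates all odd classes. Since $N^-\cong N$, we can apply Proposition~\ref{propExtremal} again to obtain a non-zero brane in the $e'$-summand for $N^-$.

The product of these two branes is a non-zero object of the $(e'\otimes e)$-summand, which also contains $\Delta_e$. The corresponding factor of $\QH^*(N^-\times N)$ is one-dimensional, so Proposition~\ref{propFacts}\,\ref{fField} completes the proof.
\end{proof}

\subsection{Induction on the genus}

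Call a brane in $N_g$ \emph{standard} if it is supported on a translate of some $L_{g,h}$, where we require $h=1$ if $\Char\kk=2$. Theorem~\ref{TheoremA} and Corollary~\ref{CorollaryB} follow from Proposition~\ref{propResolved} and the next result.

\begin{Proposition}\label{propInduction}
For every $g\geq1$ and every background class, the diagonal of $N_g$ is split-generated by finitely many products $K_j\times L_j$ with each $L_j$ standard.
\end{Proposition}

\begin{proof}
For $g=1$ the diagonal is a product of two points. Take $g\geq2$, and suppose that the diagonal of $N_{g-1}$ is split-generated by products $K'_j\times L'_j$ with $L'_j$ standard.

Apply the exact functor associated to the correspondence $C\times C$ from $N_{g-1}^-\times N_{g-1}$ to $N_g^-\times N_g$. By Theorem~\ref{thmQuilts}\,\ref{qCompose} and Section~\ref{sscTwists}, it sends each of these branes to its preimage under $\pi\times\pi$. The preimage of the diagonal is $Z$, so
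\[
Z\in\bigl\langle\pi^{-1}(K'_j)\times\pi^{-1}(L'_j)\bigr\rangle.
\]
Each $\phi\in\Gamma_{g-1}$ extends by the identity over the last handle to an element $\hat\phi\in\Gamma_g$. This preserves $V$ and satisfies
\begin{equation}\label{eqEquivariant}
\pi\circ\hat\phi=\phi\circ\pi.
\end{equation}
So the $\pi^{-1}(L'_j)$ are standard. Thus $Z$, and hence every translate of $Z$, is split-generated by products of the required form.

Now write $\Delta$ as the finite direct sum of the $\Delta_e$, over the primitive even idempotents $e$. Proposition~\ref{propDichotomy} deals with those for which $Z_e\neq0$, and Lemma~\ref{lemTorusDiagonal} deals with the rest.
\end{proof}

\section{Proof of Theorem~\ref{TheoremC}}\label{secThmC}

From now on $\Char\kk=0$, so the primitive even idempotents are the non-zero $e_\lambda$. By Propositions~\ref{propResolved}\,\ref{resGen} and~\ref{propInduction} we have $\calD^\#(N_g)_\lambda=\calD(N_g)_\lambda$ for all $g$. Correspondences therefore induce functors between the categories $\calD$ themselves. We write $\phi$ for the functor $\Phi_{\Gr(\phi)}$.

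\subsection{Invariant subcategories}

The translates of an object split-generate a $\Gamma_g$-invariant thick subcategory, so Theorem~\ref{TheoremC} is a consequence of the following.

\begin{Proposition}\label{propIrreducible}
For every $g\geq1$, every background class and every $\lambda$, a non-zero $\Gamma_g$-invariant thick subcategory $\calI\subset\calD(N_g)_\lambda$ is the whole category.
\end{Proposition}

\begin{proof}
Since the category is non-zero, $\lambda$ is an eigenvalue. If $g=1$ or $\lambda$ is extremal, then its generalised eigenspace is one-dimensional and Proposition~\ref{propFacts}\,\ref{fField} applies. So assume that $g\geq2$, that $\lambda$ is not extremal, and that the result holds in genus $g-1$. Consider the functors
\[
F=\Phi_C\colon\ \calD(N_{g-1})_\lambda\to\calD(N_g)_\lambda
\qquad\text{and}\qquad
G=\Phi_{C^t}\colon\ \calD(N_g)_\lambda\to\calD(N_{g-1})_\lambda.
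\]
They satisfy $FG\cong\Phi_Z$, and the translates of $Z$ induce the functors $\phi'FG\phi$ for $\phi,\phi'\in\Gamma_g$.

By Theorem~\ref{thmMunoz}\,\ref{mOdd} and Lemma~\ref{lemAnnihilate}, we have $Z_{e_\lambda}\neq0$. Propositions~\ref{propDichotomy} and~\ref{propResolved}\,\ref{resGen} then give
\begin{equation}\label{eqReconstruct}
E\in\langle\phi'FG\phi(E)\mid\phi,\phi'\in\Gamma_g\rangle\qquad\text{for every }E\in\calD(N_g)_\lambda.
\end{equation}

Let $\calJ\subset\calD(N_{g-1})_\lambda$ be the full subcategory of objects that $F$ sends into $\calI$. It is thick because $F$ is exact. It is $\Gamma_{g-1}$-invariant because \eqref{eqEquivariant} gives $F\phi\cong\hat\phi F$.

We claim that $\calJ$ is non-zero. Applying \eqref{eqReconstruct} to a non-zero object of $\calI$, and using invariance of $\calI$, we find $E\in\calI$ with $G(E)\neq0$. From \eqref{eqTriangle} we get an exact triangle
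\[
FG(E)\to E\to t(E)\to,
\]
whose last two terms lie in $\calI$. Hence $FG(E)\in\calI$, so $G(E)$ is a non-zero object of $\calJ$.

By the inductive hypothesis $\calJ$ is all of $\calD(N_{g-1})_\lambda$. So $\calI$ contains the image of $F$, together with all its translates. By \eqref{eqReconstruct} it contains every object.
\end{proof}

\subsection{Generation by a single Lagrangian}

\begin{proof}[Proof of Corollary~\ref{CorollaryD}]
Since the generalised eigenspaces are local, the kernel of $\CO^0_\bL$ is nilpotent if and only if $\CO^0_\bL(e_\lambda)\neq0$ for every eigenvalue $\lambda$. By Theorem~\ref{TheoremA} the category $\Fuk(N_g)_\lambda$ is non-zero for each eigenvalue. So by Theorem~\ref{TheoremC} it suffices to show that $\CO^0_\bL(e_\lambda)\neq0$ exactly when $L$ supports a non-zero object of $\Fuk(N_g)_\lambda$.

If $(L,\rho)$ is such an object, then $\CO^0_\bL(e_\lambda)$ specialises at $\rho$ to the unit, so is non-zero.

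Conversely, suppose there is no such object. Let $M$ be the Floer complex of $\bL$, which is a finite rank free $S$-module. For each maximal ideal $\mathfrak{n}\subset S$, the complex $M/\mathfrak{n}M$ is the Floer complex of a rank-$1$ local system on $L$. By our supposition and Proposition~\ref{propFacts}\,\ref{fAKS}, $e_\lambda$ acts as zero on its cohomology.

The ring $S$ is a finite product of Laurent polynomial rings, so the maximal ideal of $S_\mathfrak{n}$ is generated by a regular sequence $z_1,\dots,z_r$. Put $M_j=M_\mathfrak{n}/(z_1,\dots,z_j)M_\mathfrak{n}$. The long exact sequence for multiplication by $z_j$ gives an injection
\[
e_\lambda\rH^*(M_{j-1})\big/z_j\,e_\lambda\rH^*(M_{j-1})\hookrightarrow e_\lambda\rH^*(M_j).
\]
Descending induction on $j$ and Nakayama's lemma show that $e_\lambda\rH^*(M)_\mathfrak{n}=0$. This holds for all $\mathfrak{n}$, so $\CO^0_\bL(e_\lambda)=0$.
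\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorollaryE}]
For each eigenvalue $\lambda$, Lemma~\ref{lemCritical} provides a non-zero object $(T_g,\rho_\lambda)$ of $\Fuk(N_g)_\lambda$. Its translates split-generate by Theorem~\ref{TheoremC}. Finitely many suffice, because the category has a finite set of split-generators by Theorem~\ref{TheoremA}.

The localised mirror functor of a translate $\phi(T_g)$ sends an object $K$ to its Floer complex with $\phi(\bT)$ over $S$, viewed as a matrix factorisation of $W-\lambda$. If this is contractible, then so is its specialisation at $\rho_\lambda$, and hence $\HF^*(\phi(T_g,\rho_\lambda),K)=0$. An object orthogonal to a set of split-generators is zero. The converse holds because the functors are cohomologically unital.
\end{proof}

\end{document}
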